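\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Betti numbers in the dense regime]{Limit theorems for Betti numbers of\\ dense random geometric complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Central limit theorems for the Betti numbers of random \v{C}ech and Vietoris-Rips complexes are known when the average degree tends to zero or to a constant. Kahle and Meckes conjectured that they persist at higher densities. Once the average degree diverges, this has been known only for the number of components, and even the order of the higher expected Betti numbers has been open.

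We prove that in both models the Betti numbers are jointly asymptotically normal, from a constant average degree up to within $O(\log\log n)$ of the point, of order $\log n$, at which the random homology vanishes. The sample is drawn from a density bounded above and below on a closed Riemannian manifold or a convex body. For \v{C}ech complexes on closed manifolds with H\"older density, we also find the exact asymptotics of the mean and variance, and show that the central limit theorem holds precisely when the mean diverges.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a complex built at scale $r$ on $n$ random points in dimension $d$ is governed by $\Lambda=\omega_dnr^d$, where $\omega_d$ is the volume of the unit ball. This quantity is proportional to the average degree. Kahle and Meckes \cite{KM} proved limit theorems for the Betti numbers $\beta_k$ in the sparse regime $\Lambda\to0$. They conjectured that central limit theorems hold for all Betti numbers at once when $\Lambda$ exceeds some constant, and they proposed an extension to Riemannian manifolds. The case of constant $\Lambda$ has since been treated in Euclidean space \cite{YSA,Trinh,KP}. In the dense regime $\Lambda\to\infty$, earlier work mainly concerns the vanishing of homology when $\Lambda$ has order $\log n$ \cite{Kahle,BW,BO,Bob}. Penrose and Yang \cite{PY} proved a central limit theorem for $\beta_0$ in this regime and left the higher Betti numbers open. The order of $\E[\beta_k]$ is recorded as unknown in the surveys \cite{BKa,BKr}.

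Our first result applies to both the \v{C}ech and the Vietoris-Rips complex, for a density bounded above and below on a closed manifold or a convex body. We show that for every $k\ge1$,
$$\frac{\beta_k-\E[\beta_k]}{\sqrt{\var[\beta_k]}}\Rightarrow\cN(0,1),$$
jointly in $k$, provided that $\Lambda$ exceeds a constant and $\E[\beta_k]/\Lambda^{2k+2}\to\infty$ (Theorem \ref{clt}). Some hypothesis of the latter kind is needed, because $\beta_k$ becomes constant when $\Lambda$ is large enough.

For the \v{C}ech complex on a closed manifold we obtain a complete answer (Theorem \ref{cech}). For instance, take the uniform distribution on a manifold of unit volume, and let $\Lambda\to\infty$. Then
$$\E[\beta_k]\simeq\var[\beta_k]\simeq
\begin{cases}c_{d,k}\,n\Lambda^{k-2}e^{-\Lambda},&1\le k\le d-2,\\ c_{d,d-1}\,n\Lambda^{d-1}e^{-\Lambda},&k=d-1,\end{cases}$$
whenever the right-hand side diverges. The constants are explicit; for example $c_{3,1}=64/(3\pi^2)$. The central limit theorem holds in exactly this range, and different Betti numbers are asymptotically independent.

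For the Vietoris-Rips complex we have no such formula, but we can still locate the range of the central limit theorem (Theorem \ref{range}). In each degree, the random homology disappears within a window of bounded width in $\Lambda$, and the central limit theorem holds up to distance $O(\log\log n)$ from that window. We do not decide what happens in the remaining gap.

The main device is to repair the sample by placing an artificial vertex in each small empty ball. The repaired complex has the homology of the underlying space, and its homology relative to the original complex splits into local pieces. Stein's method and Poissonization then apply, in the manner of \cite{Penrose,KM}. For the \v{C}ech complex we compute the local pieces from the Voronoi diagram. For the Vietoris-Rips complex we show that each piece is carried by a tiny fraction of the nearby points, so that it tends to survive thinning.

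\subsection{Notation and conventions}

Throughout, $d\ge2$, and $M$ is a closed connected smooth Riemannian $d$-manifold or a convex body in $\R^d$. Open balls in $M$ are denoted $B(x,t)$; their volume is $\Theta(t^d)$ for small $t$. The points $X_1,X_2,\ldots$ are i.i.d.\ with a density $f$ on $M$ which is bounded and bounded away from zero. We consider two samples,
$$\X_n=\{X_1,\ldots,X_n\}\qquad\text{and}\qquad\p_n=\X_N,$$
where $N$ is an independent Poisson variable with mean $n$. All results hold for both. We always assume that $r=r(n)\to0$. Homology is taken over a fixed field.

We write $A_n\simeq B_n$ if $A_n/B_n\to1$, and use $\Rightarrow$ for weak convergence and $d_1$ for the $L_1$-Wasserstein distance. An event holds a.a.s.\ if its probability tends to one. For a random variable $F$, put $F^*=(F-\E[F])/\sqrt{\var[F]}$. Positive constants $c,C$ may change from line to line and never depend on $n$ or $r$. For the Mecke formula and the Poincar\'e inequality for Poisson processes, see \cite{LP}.

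\section{Random geometric complexes}

\begin{definition}
Let $P\subseteq M$ be finite. The {\it \v{C}ech complex} $\cC(P,r)$ is the nerve of the balls $B(p,r)$, $p\in P$. The {\it Vietoris-Rips complex} $VR(P,r)$ consists of the subsets of $P$ of diameter less than $2r$.
\end{definition}

In this section $K(P)$ denotes either complex, and $\beta_k$ is the $k$th Betti number of $K(\X_n)$ or of $K(\p_n)$. The degree $k\ge1$ is fixed. For the \v{C}ech complex we require $k\le d-1$, since its higher Betti numbers are at most one.

\begin{thm}\label{clt}
There is a constant $\Lambda_0\ge1$, depending only on $M$ and $f$, such that the following hold for $\Lambda\ge\Lambda_0$.
\begin{enumerate}
\item If $\E[\beta_k]/\Lambda^{2k+2}\to\infty$, then $\beta_k^*\Rightarrow\cN(0,1)$. The hypothesis is automatic if $\Lambda$ is bounded.
\item If $k_1,\ldots,k_l$ all satisfy this hypothesis, then $(\beta_{k_1}^*,\ldots,\beta_{k_l}^*)\Rightarrow\cN(0,\Sigma)$ along every subsequence on which the covariance matrix has a limit $\Sigma$.
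\item If $\Lambda\to\infty$ and $\E[\beta_k]\to\infty$, then
$$(1-o(1))\E[\beta_k]\le\var[\beta_k]\le C\Lambda^{k+1}\E[\beta_k]$$
and
$$d_1\big(\beta_k^*,\cN(0,1)\big)\le C\left(\frac{\Lambda^{k+1}}{\sqrt{\E[\beta_k]}}+e^{-c\Lambda}\right).$$
\end{enumerate}
\end{thm}

We begin with the topology, and use three standard facts valid for small $r$. First, balls of radius $O(r)$ are convex, and the distance to the center is convex along geodesics in such a ball. Second, every set of diameter less than $2r$ lies within distance $3r/2$ of some point of $M$; this is Jung's theorem, applied in normal coordinates. Third, $\cC(P,r)$ is homotopy equivalent to $U(P):=\bigcup_{p\in P}B(p,r)$, compatibly with inclusions of covers. This is the nerve theorem; see \cite{BKRR} for the versions used here.

The next lemma is in the spirit of the link arguments of \cite{Kahle,Zar}. It will later be needed at many different scales $h$.

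\begin{lemma}\label{link}
Let $P\subseteq M$ be finite, $v\in M\setminus P$ and $0<h\le r$. Suppose that $P$ meets every ball $B(y,h/4)$ with $\dist(y,v)\le3h/4$. Then the inclusion $K(P)\subseteq K(P\cup\{v\})$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
For the \v{C}ech complex, let $x\in B(v,r)$. Move from $v$ towards $x$ by a distance $\min(h/2,\dist(v,x))$ to reach a point $y$. Then $B(y,h/4)\subseteq B(x,r)$, so $x\in U(P)$. Thus $U(P\cup\{v\})=U(P)$.

For the Vietoris-Rips complex, we show that the link of $v$ is contractible. The set $T=P\cap B(v,h)$ is a nonempty simplex of the link. Let $\sigma$ be any simplex of the link, and choose $o$ within $3r/2$ of every point of $\sigma\cup\{v\}$. Let $y$ lie a fraction $t=h/(2r)$ of the way from $v$ to $o$. Then $\dist(y,v)\le3h/4$, and for $w\in\sigma$,
$$\dist(y,w)\le(1-t)2r+3tr/2=2r-h/4.$$
A point of $P\cap B(y,h/4)$ therefore belongs to $T$ and spans a simplex with $\sigma$. So the link is covered by the closed stars of the vertices of $T$. Any intersection of these stars is a cone, because the link is a flag complex and $T$ is a simplex. The nerve theorem finishes the proof.
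\end{proof}

Call $P$ {\it full} if it meets every ball of radius $r/4$. By Lemma \ref{link} with $h=r$, adding points to a full set does not change the homotopy type of $K(P)$. It follows that
$$H_*(K(P))\cong H_*(M)\qquad\text{if $P$ is full.}$$
For the \v{C}ech complex this is the nerve theorem. For the Vietoris-Rips complex, pass to the direct limit over finite supersets of $P$, and use Hausmann's theorem \cite{Haus} that $VR(M,r)$ is homotopy equivalent to $M$ for small $r$. (This is a form of Latschev's theorem \cite{Lat}.)

\begin{definition}
Fix a maximal $r/8$-separated set $Z\subseteq M$, and call its elements {\it sites}. A site $z$ is {\it empty} if $P\cap B(z,r/8)=\emptyset$. Join two sites if their distance is less than $2r$. A {\it cluster} is a connected component of the set of empty sites. For a cluster $D$, let
$$b_k(D):=\dim H_{k+1}\big(K(P\cup D),K(P)\big),\qquad W_k(P):=\sum_Db_k(D).$$
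A cluster, and each of its sites, is called {\it active} if $b_k(D)>0$.
\end{definition}

There are $\Theta(r^{-d})$ sites, and the graph on them has bounded degree. The union $P^+$ of $P$ and its empty sites is full. The open sets $U(D)$ are disjoint and cover $M\setminus U(P)$, so each $V_D:=U(D)\setminus U(P)$ is compact. For the \v{C}ech complex, excision gives
\begin{equation}\label{excision}
b_k(D)=\dim H_{k+1}(M,M\setminus V_D).
\end{equation}
For either complex, counting the $(k+1)$-simplices which meet $D$ gives
\begin{equation}\label{crude}
b_k(D)\le\sum_{z\in D}\big(|P\cap B(z,2r)|+C\big)^{k+1}.
\end{equation}

\begin{lemma}\label{sandwich}
For every finite $P\subseteq M$,
$$W_k(P)-\beta_{k+1}(M)\le\beta_k(K(P))\le W_k(P)+\beta_k(M).$$
If $W_k(P)=0$, $k\ne d$, and all clusters have $O(1)$ sites, then $\beta_k(K(P))=\beta_k(M)$ for small $r$.
\end{lemma}

\begin{proof}
A simplex of $K(P^+)$ meets at most one cluster. The chain complex of the pair $(K(P^+),K(P))$ is therefore the direct sum of those of the pairs $(K(P\cup D),K(P))$. Let $\iota_j$ be the map $H_j(K(P))\to H_j(K(P^+))\cong H_j(M)$. The long exact sequence gives
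$$W_k(P)=\dim\operatorname{coker}\iota_{k+1}+\dim\ker\iota_k,$$
and the inequalities follow.

For the last statement it suffices to show that $\iota_k$ is onto, and we may assume that $M$ is closed. Consider the \v{C}ech complex first. Each component of the map
$$H_k(M)\to H_k(M,U(P))=\bigoplus_DH_k(M,M\setminus V_D)$$
factors through $H_k(M,M\setminus\overline B)=0$, where $\overline B$ is a small closed ball containing $V_D$. Hence $\iota_k$ is onto. Next, the composite $\cC(P^+,r)\subseteq VR(P^+,r)\subseteq\cC(P^+,2r)$ is a homology isomorphism. The first inclusion is thus injective on homology, and so bijective by comparing dimensions. Since $\cC(P,r)\subseteq VR(P,r)$, surjectivity passes to the Vietoris-Rips complex.
\end{proof}

\medskip

Now let $P$ be one of the two random samples. The balls $B(z,r/16)$ are disjoint, so
\begin{equation}\label{void}
\P[\text{$m$ given sites are all empty}]\le e^{-cm\Lambda}.
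\end{equation}
By \eqref{crude} and Cauchy-Schwarz,
\begin{equation}\label{upper}
\E[W_k(P)]\le Cr^{-d}e^{-c\Lambda}.
\end{equation}
In particular, $\E[\beta_k]\to\infty$ forces $\Lambda=O(\log n)$. Error terms will be measured against
$$u:=\E[\text{number of active sites for }\p_n].$$

\begin{lemma}\label{ubounds}
There is a constant $C_0$ such that $r^{-d}e^{-C_0\Lambda}\le u\le Cr^{-d}e^{-c\Lambda}$ for all small $r$ and all $\Lambda\ge1$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{void}. For the lower bound we use the minimal spheres of \cite{Kahle,KM}. Let $z$ be one of the $\Theta(r^{-d})$ sites for which $B(z,5r)$ misses $\partial M$, and fix a small $\epsilon>0$. In normal coordinates at $z$, take a regular $(k+1)$-simplex for the \v{C}ech complex, or a regular $(2k+2)$-gon for the Vietoris-Rips complex. Give it center $z$ and circumradius $(1+\epsilon)r$.

With probability at least $e^{-C\Lambda}$, the set $\p_n\cap B(z,5r)$ consists of exactly one point within $\epsilon^2r$ of each vertex. These points span a component of $K(\p_n)$ which is a $k$-sphere, namely the boundary of a simplex or of a cross-polytope. The site $z$ is empty, and the cone from $z$ over this sphere lies in $K(\p_n\cup\{z\})$. The cone is a relative cycle whose boundary is nonzero in $H_k(K(\p_n))$, so $z$ is active.
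\end{proof}

We next discard the large clusters. Order the sites, let $s$ be a large integer, and put
$$L=2s+2,\qquad\Omega_z=B(z,Lr).$$
A cluster $D$ with first site $z$ is {\it tame} if $|D|\le s$ and $|P\cap\Omega_z|\le s^{d+1}\Lambda$, and {\it wild} otherwise. Let $\xi_z=b_k(D)$ if $z$ is the first site of a tame cluster $D$, and let $\xi_z=0$ otherwise. Put $\hW_k(P)=\sum_z\xi_z$. Then $\xi_z$ is determined by $P\cap\Omega_z$, and for fixed $s$,
\begin{equation}\label{bounded}
0\le\xi_z\le C\Lambda^{k+1}.
\end{equation}

\begin{lemma}\label{wild}
There is $\Lambda_0=\Lambda_0(M,f)$ such that for $\Lambda\ge\Lambda_0$ and all large $s$, a given site lies in a wild cluster with probability at most $Ce^{-cs\Lambda}$. Moreover, $F=W_k(P)-\hW_k(P)$ satisfies
$$\E[F]+\var[F]\le Cr^{-d}e^{-cs\Lambda}.$$
Here $c$ and $C$ do not depend on $s$.
\end{lemma}

\begin{proof}
A given connected set $D$ of $m$ sites is a wild cluster with probability at most $e^{-c(m+s)\Lambda}$. For $m>s$ this follows from \eqref{void}. For $m\le s$ it follows from the Chernoff bound, since $|P\cap\Omega_z|$ has mean $O(s^d\Lambda)$. At most $C^m$ connected sets of $m$ sites contain a given site. These constants do not involve $k$, and summing over $D$ proves the first claim once $\Lambda_0$ is large.

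Let $F_D=b_k(D)$ if $D$ is a wild cluster and $F_D=0$ otherwise, so that $F=\sum_DF_D$. The right side of \eqref{crude} has $L^4$ norm at most $Cm\Lambda^{k+1}$. By H\"older's inequality and the same summation,
$$\sum_{D\ni z}\|F_D\|_2\le Ce^{-cs\Lambda}.$$
This bounds $\E[F]$. The estimate holds equally for $\X_{n-1}$ and $\p_n$, with or without one additional fixed point $x$. Adding $x$ can change $F_D$ only if $D$ contains one of the $O(s^d)$ sites within $Lr$ of $x$. The Efron-Stein inequality for $\X_n$, or the Poincar\'e inequality for $\p_n$, now gives $\var[F]\le Cns^{2d}e^{-2cs\Lambda}$. This suffices, as $n=\Lambda r^{-d}/\omega_d$.
\end{proof}

Whenever $\Lambda\to\infty$, we fix $s$ so large that the exponent in Lemma \ref{wild} satisfies
\begin{equation}\label{schoice}
cs\ge C_0+\sup f+1.
\end{equation}
Write $q_z=\P[\xi_z(\p_n)>0]$ and $q=\sum_zq_z$. The next lemma removes both the truncation and the Poissonization.

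\begin{lemma}\label{reduce}
Suppose that $\Lambda\to\infty$ and $\Lambda=O(\log n)$. Let $P$ be either sample, and put $\Delta=W_k(P)-\hW_k(\p_n)$. Then $q=\Theta(u)$, and
$$\E|\Delta|+\var[\Delta]+\P[P\text{ has a wild cluster}]\le Ce^{-c\Lambda}u.$$
\end{lemma}

\begin{proof}
By Lemmas \ref{ubounds} and \ref{wild} and \eqref{schoice}, the expected number of sites in wild clusters is $O(e^{-\Lambda}u)$, and so are the mean and variance of $W_k(P)-\hW_k(P)$. In particular $q\le u\le sq+o(u)$. Since all variables are integer-valued, it remains to prove that
\begin{equation}\label{depoisson}
\E\big[(\hW_k(\X_n)-\hW_k(\p_n))^2\big]\le Ce^{-c\Lambda}u.
\end{equation}
The event $|N-n|>n^{2/3}$ has probability at most $2e^{-cn^{1/3}}$. It can be ignored, because $\hW_k\le n^2$ and $e^{-\Lambda}u\ge n^{-C}$. Condition on a value of $N$ outside this event. Put $m=\min(n,N)$, $m'=\max(n,N)$ and $t=(m'-m)/n$, and call $X_i$ {\it new} if $m<i\le m'$.

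Let $p=\int_{\Omega_z}f$. For $j=O(\Lambda)$, the ratio of the binomial$(m,p)$ and Poisson$(np)$ probabilities of the value $j$ is at most $(m/n)^je^{(n-m+j)p}\le2$. Given their number, the points in $\Omega_z$ have the same law in both models. Hence $\P[\xi_z(\X_m)>0]\le2q_z$, and likewise for $m'$.

Let $J_z$ be the event that $\xi_z(\X_m)\ne\xi_z(\X_{m'})$. It requires a new point in $\Omega_z$, and one of the two values must be positive. Given $\xi_z(\X_m)>0$, a new point lies in $\Omega_z$ with probability at most $ntp\le Ct\Lambda$. Given $\xi_z(\X_{m'})>0$, there are $O(\Lambda)$ points in $\Omega_z$, and by exchangeability each is new with probability at most $t$. Thus
$$\P[J_z]\le Ct\Lambda q_z.$$

Suppose that $\Omega_z\cap\Omega_{z'}=\emptyset$, and condition on the indices and positions of the points in $\Omega_z$. On $J_z$, these include only $O(\Lambda)$ points of $\X_m$. The event $J_{z'}$ requires that the other points of $\X_m$ avoid $B(z',r/8)$ and that a new point fall in $\Omega_{z'}$. So $\P[J_{z'}\mid J_z]\le Ct\Lambda e^{-c\Lambda}$. Summing over pairs of sites and using \eqref{bounded},
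$$\E\big[(\hW_k(\X_m)-\hW_k(\X_{m'}))^2\big]\le C\Lambda^{2k+3}q\,\big(t+nt^2e^{-c\Lambda}\big).$$
Finally $\E[nt^2]=1$ and $\E[t]\le n^{-1/2}\le e^{-c\Lambda}$, which proves \eqref{depoisson}.
\end{proof}

Two normal approximation theorems are needed, both proved by Stein's method. We state the special cases that we use.

\begin{thm}[\cite{BKR}]\label{stein}
Let $F=\sum_iF_i$, where the $F_i$ have a dependency graph of bounded degree, and let $\tau^2=\var[F]>0$. Then
$$d_1\big(F^*,\cN(0,1)\big)\le C\tau^{-3}\sum_i\E|F_i|^3,$$
where $C$ depends only on the bound for the degree.
\end{thm}

\begin{thm}[{\cite[Theorem 2.5]{Chat}}]\label{chatterjee}
Let $F$ be a function of $\X_n$ with variance $\tau^2>0$. Suppose that moving one point changes $F$ by at most $H$. Suppose also that the effects of moving two points are additive whenever the old and new positions of the first are at distance at least $\rho$ from those of the second. Then, with $\nu=|\X_{n+4}\cap B(X_1,\rho)|$,
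$$d_1\big(F^*,\cN(0,1)\big)\le C\big(\sqrt n\,H^2\,\E[\nu^4]^{1/4}\tau^{-2}+nH^3\tau^{-3}\big).$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{clt}]
Write $z\sim z'$ if $\Omega_z\cap\Omega_{z'}\ne\emptyset$. For the Poisson sample this is a dependency graph of bounded degree for the $\xi_z$. By passing to subsequences, we may assume that $\Lambda$ tends to infinity or is bounded.

Suppose first that $\Lambda\to\infty$ and $\E[\beta_k]\to\infty$. Let $w$ and $\tau^2$ be the mean and variance of $\hW_k(\p_n)$. By \eqref{void} and \eqref{bounded}, $\E[\xi_z]\le Ce^{-c\Lambda}$, so
\begin{equation}\label{variance}
\tau^2=\sum_z\E[\xi_z^2]+\sum_{z\sim z',\,z\ne z'}\E[\xi_z\xi_{z'}]-O(e^{-c\Lambda}w).
\end{equation}
The $\xi_z$ are nonnegative integers, and therefore
$$(1-o(1))w\le(1-o(1))\sum_z\E[\xi_z^2]\le\tau^2\le C\Lambda^{k+1}w.$$
In particular $\sum_z\E[\xi_z^3]\le C\Lambda^{k+1}\tau^2$. By Theorem \ref{stein}, $\hW_k(\p_n)^*$ is within $C\Lambda^{k+1}/\tau$ of $\cN(0,1)$.

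By Lemma \ref{sandwich}, $\beta_k=\hW_k(\p_n)+\Delta+O(1)$. Since $u=O(q)$ and $q\le w$, Lemma \ref{reduce} gives $\E[\beta_k]\simeq w$, $\var[\beta_k]\simeq\tau^2$, and
$$\|\beta_k^*-\hW_k(\p_n)^*\|_2\le C(e^{-c\Lambda}+1/\tau).$$
This proves (3), and hence (1). For (2), use the same $s$ in every degree. A linear combination of the $\hW_{k_i}(\p_n)^*$ is then a sum over the same dependency graph, and the sum of the third absolute moments of its terms tends to zero. If its limiting variance is positive, Theorem \ref{stein} applies; otherwise it tends to zero. The Cram\'er-Wold device gives (2).

Now suppose that $\Lambda$ is bounded. Choose $\Theta(n)$ disjoint balls $B(z,5r)$ missing $\partial M$. Call one of them {\it good} if its sample points either form the configuration in the proof of Lemma \ref{ubounds}, or are equally many and all lie in $B(z,r/2)$. The two types contribute $1$ and $0$ to $\beta_k$, and each has probability at least $c$. Given which balls are good and the sample outside them, the types are independent. Hence $\E[\beta_k]\ge cn$ and $\var[\beta_k]\ge cn$.

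By Lemmas \ref{sandwich} and \ref{wild}, a fixed linear combination of the $\beta_{k_i}^*$ is therefore within $Ce^{-cs}+o(1)$ in $L^2$ of a variable $n^{-1/2}(F-\E[F])$. Here $F=\sum_zF_z$, and for fixed $s$ the $F_z$ are uniformly bounded functions of the sample in $\Omega_z$. Apply Theorem \ref{stein} for $\p_n$, or Theorem \ref{chatterjee} with $\rho=2Lr$ for $\X_n$. In either case $n^{-1/2}(F-\E[F])$ is at $d_1$-distance $o(1)$ from the centered normal law with the same variance. (This is trivial if that variance tends to zero.) Letting $n\to\infty$ and then $s\to\infty$ proves (1) and (2).
\end{proof}

\section{Random \v{C}ech complexes}

In this section $M$ is closed, $f$ is H\"older continuous, and $K(P)=\cC(P,r)$. For a uniform Poisson sample with $\Lambda\to\infty$, the bounds
$$cn\Lambda^{k-2}e^{-\Lambda}\le\E[\beta_k]\le\beta_k(M)+Cn\Lambda^ke^{-\Lambda}$$
are due to Bobrowski and Weinberger \cite{BW} on the torus, and to Bobrowski and Oliveira \cite{BO} on general manifolds. Bobrowski \cite{Bob} found the sharp threshold for homological connectivity on the torus, and traced the last cycles to short-lived critical faces. We use the same faces. In degree $d-1$ the problem amounts to counting uncovered regions, whose number and shape at high intensity were studied by Hall \cite{Hall}.

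\begin{definition}
The {\it center} and {\it radius} of an affinely independent set $\sigma\subseteq\R^d$ are those of the smallest sphere through its points. The simplex $\sigma$ is {\it centered} if the center is in the relative interior of its convex hull. A centered simplex $\sigma\subseteq Y$ is {\it critical} for $Y$ if no point of $Y$ lies inside that sphere.
\end{definition}

Let $\kappa_j$ be the mean number per unit volume of critical $j$-simplices of a unit-rate Poisson process in $\R^d$. An integral formula is given in \cite{ENR}, where this constant is called $C^d_{j,j}$. Let $\ell_k$ be the mean length of the projection of a uniform unit vector of $\R^d$ to a subspace of dimension $d-k$. Define
$$\alpha_k=k-2,\qquad c_{d,k}=\frac{\kappa_k}{(k-1)!\,d\,\ell_k^2}\qquad(1\le k\le d-2),$$
and $\alpha_{d-1}=d-1$, $c_{d,d-1}=\kappa_d/(d-1)!$. For $d=3$, for example, $\kappa_1=4$ and $\ell_1=\pi/4$. Finally, put
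$$m_k:=c_{d,k}\,n\int_M(\Lambda f(x))^{\alpha_k}e^{-\Lambda f(x)}f(x)\,dx.$$

\begin{thm}\label{cech}
Let $1\le k\le d-1$ and $\Lambda\to\infty$.
\begin{enumerate}
\item If $m_k\to\infty$, then $\E[\beta_k]\simeq\var[\beta_k]\simeq m_k$, and $(\beta_k^*,\ldots,\beta_{d-1}^*)$ converges weakly to a vector of independent standard normal variables.
\item If $m_k$ is bounded, then so is $\E[\beta_k]$, and no affine normalization of $\beta_k$ converges to $\cN(0,1)$.
\end{enumerate}
\end{thm}

The main step is a local computation in Euclidean space. Let $Y$ be a Poisson process on $\R^d$ whose intensity is everywhere within $1/\lambda$ of $\lambda$, where $\lambda\to\infty$. All estimates are uniform over such intensities. Put
$$a=\omega_d\lambda,\qquad\delta=\frac{\log^2\lambda}{\lambda},\qquad\mu=\mu(\lambda)=c_{d,k}\lambda a^{\alpha_k}e^{-a}.$$
Call an event {\it negligible} if its probability is $O(\lambda^{-A}e^{-a})$ for every $A$. Let $B_R$ be the ball of radius $R$ about the origin, and define
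$$g(x)=\dist(x,Y)^2-1,\qquad V=\{g\ge0\},\qquad V'=\{g\ge-\delta^2\}.$$
Fix $R_0$, and put $V_0=V\cap B_{R_0}$ and $V_0'=V'\cap B_{R_0}$. Let $\cG$ be the event that any two points of $V_0'$ are less than $\delta$ apart, and that no point of $V_0'$ has more than $\log^3\lambda$ points of $Y$ within distance $1+2\delta$.

\begin{prop}\label{local}
Fix $R$ with $1\le R\le R_0-2$. Let $\zeta_R=\dim H_{d-k-1}(V_0)$ if $\cG$ holds and $V$ meets $B_R$, and let $\zeta_R=0$ otherwise. Then the complement of $\cG$ is negligible, and
$$\E[\zeta_R]\simeq\omega_dR^d\mu,\qquad\E[\zeta_R(\zeta_R-1)]=o(\mu).$$
\end{prop}

\begin{proof}
We use the following consequence of the Mecke formula and scaling \cite{ENR}. Describe a centered $j$-simplex by its center $x$, its shape, and $v=a\rho^d$, where $\rho$ is its radius. For constant intensity $\lambda$, the centered $j$-simplices of $Y$ have intensity
\begin{equation}\label{mecke}
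\frac{\kappa_j\lambda}{(j-1)!}\,v^{j-1}\,dv\,dx,
\end{equation}
and the shape has a fixed law independent of $(x,v)$. Such a simplex is critical with probability $e^{-v}$. For our nearly constant intensity, \eqref{mecke} and the void probabilities of sets of bounded volume change by factors $1+o(1)$.

\smallskip
{\it Step 1: the event $\cG$.} If $x\in V_0'$, then the nearest point of the grid $\lambda^{-1}\mathbb{Z}^d$ is the center of a ball of radius $1-C/\lambda$ which misses $Y$. There are $O(\lambda^d)$ relevant grid points, and each has this property with probability $O(e^{-a})$. Two such balls with centers at least $\delta/2$ apart cover a volume at least $\omega_d+c\delta$, so both miss $Y$ with probability $O(e^{-a-c\log^2\lambda})$. Given that one of them misses $Y$, the number of points within $1+3\delta$ of its center is Poisson with mean $O(\log^2\lambda)$. It exceeds $\log^3\lambda$ with probability at most $e^{-\log^3\lambda}$. So the complement of $\cG$ is negligible.

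\smallskip
{\it Step 2: the Voronoi diagram.} In this step, assume that $\cG$ holds and that $V$ meets $B_R$. Then $V_0$ and $V_0'$ are compact subsets of $B_{R+\delta}$, and are open in $V$ and $V'$ respectively. If $x=\sum t_ix_i$ is a convex combination of points of $V_0$ and $p\in Y$, then
$$|x-p|^2=\sum t_i|x_i-p|^2-\sum t_i|x_i-x|^2\ge1-\delta^2.$$
So $V_0'$ contains the convex hull of $V_0$, and the inclusion $V_0\subseteq V_0'$ is null-homotopic.

For nonempty $\sigma\subseteq Y$, the Voronoi face $F_\sigma$ consists of the points whose nearest points in $Y$ include $\sigma$. Almost surely, each nonempty face is a convex polytope of dimension $d+1-|\sigma|$. Every point of $V_0'$ is within $\delta$ of the complement of $V'$, and so within $1+\delta$ of $Y$. By the definition of $\cG$,
\begin{equation}\label{polylog}
\text{at most $\log^C\lambda$ Voronoi faces meet $V_0'$.}
\end{equation}

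Let $\cV$ and $\cV'$ be the complexes of Voronoi faces contained in $V_0$ and in $V_0'$. They are deformation retracts of these sets. Indeed, if a face $F$ is not contained in $V$, then $F\setminus V$ is the intersection of $F$ with an open ball. It is convex and contains a relative interior point of $F$. Radial projection from that point pushes $F\cap V$ into $\partial F$ without leaving $V$. Do this in order of decreasing dimension, and argue in the same way for $V'$. It follows that $\cV\subseteq\cV'$ is null-homotopic.

The function $g$ has a unique minimum point on each face. By a theorem of Bauer and Edelsbrunner \cite{BE} (see also \cite{ENR}), the sets $\sigma$ whose faces share a given minimum point form an interval under inclusion. The interval has just one element precisely when that element is a critical simplex, and the minimum point is then its center. Filter the Voronoi diagram by decreasing minimum of $g$. An interval with more than one element contributes an acyclic relative chain complex. Thus the Morse inequalities hold for $\cV$ and for $(\cV',\cV)$. The critical cells of dimension $j$ correspond to the critical $(d-j)$-simplices with center in $V_0$ and in $V_0'\setminus V_0$, respectively.

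\smallskip
In the next three steps we define a class of {\it marked} simplices of radius at most $2$, and an exceptional event $\cE$. Let $S_t$ count the marked simplices with center in $B_t$. We shall show that
\begin{equation}\label{marks}
\E[S_{R\pm\delta}]\simeq\omega_dR^d\mu,\qquad\P[\cE]=O(\lambda^{-1/2}\mu),
\end{equation}
and that
\begin{equation}\label{squeeze}
S_{R-\delta}\le\zeta_R\le\min(1,S_{R+\delta})\qquad\text{on }\cG\setminus\cE.
\end{equation}

\smallskip
{\it Step 3: the case $k=d-1$.} Mark the critical $d$-simplices with radius in $[1,2]$; their centers lie in $V$. Let $\cE$ be the event that some critical $(d-1)$-simplex has center in $B_{R+1}$ and radius in $[\sqrt{1-\delta^2},2]$. Formula \eqref{mecke} gives \eqref{marks}, with $\P[\cE]=O(\mu/\lambda)$.

Suppose that $\cG\setminus\cE$ holds and $V$ meets $B_R$. There are no critical $1$-cells, so $H_0(\cV)\to H_0(\cV')$ is injective. As the inclusion is null-homotopic, $\cV$ is connected. Having no critical $1$-cells, it has exactly one critical $0$-cell. This proves \eqref{squeeze}.

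\smallskip
{\it Step 4: topology for $k\le d-2$.} Call a critical $k$-simplex $\sigma$ {\it shallow} if its radius is $\sqrt{1-h^2}$ with $0<h\le\delta$. Mark it if moreover $\partial F_\sigma\subseteq V$. Call a shallow simplex {\it regular} if $F_\sigma$ contains every Voronoi vertex in $V$ within distance $\delta$ of the center of $\sigma$. Let $\cE$ be the event that some shallow simplex with center in $B_{R+1}$ is not regular.

Assume $\cG\setminus\cE$. If $\zeta_R>0$, then $H_{d-k}(\cV',\cV)\ne0$, because the inclusion is null-homotopic and $d-k-1\ge1$. So some shallow $\sigma$ has its center in $V_0'$. By regularity all vertices of $\cV$ lie in $F_\sigma$, while $F_\sigma$ itself is not in $\cV$. Hence $\cV$ is a subcomplex of the $(d-k-1)$-sphere $\partial F_\sigma$. A proper subcomplex has no homology in degree $d-k-1$, so $\cV=\partial F_\sigma$. Thus $\sigma$ is marked and $\zeta_R=1$.

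Conversely, let $\sigma$ be marked with center in $B_{R-\delta}$. The face $F_\sigma$ is connected, lies in $V'$ and contains the center, so $F_\sigma\subseteq B_R$ by $\cG$. Hence $V$ meets $B_R$ and $\partial F_\sigma\subseteq\cV$. Regularity gives $\cV=\partial F_\sigma$, which determines $\sigma$. This proves \eqref{squeeze}.

\smallskip
{\it Step 5: probabilities for $k\le d-2$.} Let $\sigma$ be a centered $k$-simplex with center at the origin and radius $\sqrt{1-h^2}$, where $0<h\le\delta$. Let $\pi$ be the orthogonal projection onto the $(d-k)$-dimensional space $\sigma^\perp$. The face $F_\sigma$ lies in $\sigma^\perp$, and $g(x)=|x|^2-h^2$ on it. So $\sigma$ is marked exactly when $F_\sigma$ contains the disc of radius $h$ about the origin in $\sigma^\perp$. This says that $Y$ misses
$$\{y:|y|^2-2h|\pi y|<1-h^2\}.$$
In the direction of a unit vector $e$, this set extends to distance $1+h|\pi e|+O(h^2)$. Its volume is therefore $\omega_d(1+d\ell_kh+O(h^2))$. Substitute $v=a(1-h^2)^{d/2}$ in \eqref{mecke}, and note that $a\delta^2\to0$ and $a\delta\to\infty$. The centers of marked simplices have intensity asymptotic to
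$$\frac{\kappa_k\lambda}{(k-1)!}\,d\,a^ke^{-a}\int_0^\delta he^{-ad\ell_kh}\,dh\simeq\frac{\kappa_k\lambda a^{k-2}e^{-a}}{(k-1)!\,d\,\ell_k^2}=\mu.$$
Similarly, the expected number of shallow simplices with center in $B_{R+1}$ is $O(\mu\log^4\lambda)$.

It remains to show that few of these fail to be regular. Let $\theta$ be the distance from the origin to the relative boundary of the convex hull of $\sigma$. Suppose that $x\in V\setminus F_\sigma$ is a Voronoi vertex with $|x|\le\delta$. Some $p\in\sigma$ has $\langle x,p\rangle\ge\theta|x-\pi x|$, so
$$0\le g(x)\le|x-p|^2-1\le\delta^2-2\theta|x-\pi x|.$$
Thus $g(x)\le\delta^2$ and $|x-\pi x|\le\delta^2/\theta$. At least $d-k+1$ of the $d+1$ nearest points to $x$ are outside $\sigma$. Write them as $y_i=(1+t_i)e_i$ with $|e_i|=1$, for $0\le i\le d-k$. Then $|t_i|\le2\delta$, and expanding $|x-y_i|^2=1+g(x)$ gives
$$t_i=\langle x,\pi e_i\rangle+O(\delta^2/\theta).$$
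The $d-k+1$ vectors $\pi e_i$ are linearly dependent. So there is a unit vector $(\gamma_i)$, depending only on $\sigma$ and the directions $e_i$, such that
$$\sum_i\gamma_it_i=O(\delta^2/\theta).$$
This condition no longer involves $x$. Integrating in polar coordinates, the expected number of tuples $(y_i)$ with $|t_i|\le2\delta$ which satisfy it is $O((\lambda\delta)^{d-k+1}\delta/\theta)$. Hence, given that $\sigma$ is critical, it fails to be regular with probability at most
$$\min\big(1,\ \theta^{-1}\lambda^{-1}\log^C\lambda\big).$$

Under the law of the shape, $\P[\theta\le t]=O(t)$. Indeed, if $\theta\le t$, then the center of some facet is within $t$ of the center of $\sigma$. The opposite vertex is then within $2t$ of the smallest sphere through that facet, which confines it to a set of volume $O(t)$. Averaging over the shape, we obtain $\P[\cE]\le\mu\lambda^{-1}\log^C\lambda$. This proves \eqref{marks}.

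\smallskip
{\it Step 6: conclusion.} On $\cG$, both $\zeta_R$ and $S_{R-\delta}$ are at most $\log^C\lambda$, by \eqref{polylog}. So $\cG\cap\cE$ contributes $o(\mu)$ to their first two moments. Also $S_{R-\delta}\le|Y\cap B_{R+2}|^{d+1}$, and the event $|Y\cap B_{R+2}|>\lambda^2$ contributes $O(e^{-\lambda^2})$ to the mean of this bound. Hence the complement of $\cG$ contributes $o(\mu)$ to $\E[S_{R-\delta}]$. The proposition now follows from \eqref{marks} and \eqref{squeeze}.
\end{proof}

We now transfer this computation to $M$.

\begin{lemma}\label{moments}
If $\Lambda\to\infty$ and $\Lambda=O(\log n)$, then for the Poisson sample,
$$\sum_z\E[\xi_z]\simeq m_k,\qquad\sum_z\E[\xi_z(\xi_z-1)]+\sum_{z\sim z',\,z\ne z'}\E[\xi_z\xi_{z'}]=o(m_k).$$
\end{lemma}

\begin{proof}
Fix $R\ge2L+2$ and put $R_0=R+L+3$. For $x\in M$, let
$$T_x=\sum_{z\in Z\cap B(x,Rr)}\xi_z,\qquad\lambda=nr^df(x).$$
Let $\eta=r^\epsilon$, where $\epsilon\in(0,1)$ is a H\"older exponent for $f$. Then $\eta=O(\lambda^{-A})$ for every $A$. Use the chart $\phi=((1-\eta)r)^{-1}\exp_x^{-1}$. Normal coordinates distort distances by a factor $1+O(r^2)$ within distance $O(r)$ of $x$. So for $p$ in this range, $\phi(B(p,r))$ lies between the Euclidean balls of radii $1$ and $1+2\eta$ about $\phi(p)$.

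Let $P_x=\p_n\cap\phi^{-1}(B_{R_0+2})$. The process $\phi(P_x)$ has intensity $\lambda(1+O(\eta))$. Extend it to a process $Y$ on $\R^d$ by adding independent points of intensity $\lambda$ outside $B_{R_0+2}$. Proposition \ref{local} applies to $Y$. We claim that outside a negligible event,
\begin{equation}\label{compare}
\zeta_{R-L-1}\le T_x\le\zeta_{R+L+1}.
\end{equation}

Three events are discarded. The first is the complement of $\cG$. The second is that a wild cluster meets $B(x,Rr)$; it is negligible by Lemma \ref{wild} and \eqref{schoice}, since $a=\Lambda f(x)$. The third is that $V_0\ne\emptyset$ and some centered simplex of $\phi(P_x)$ has radius in $[1,1+2\eta]$. By \eqref{mecke} and the grid argument of Step 1, it has probability $O(\lambda^{2d+1}\eta e^{-a})$, so it too is negligible.

If $D$ is a tame cluster with first site in $B(x,Rr)$, then $\phi(V_D)\subseteq V\cap B_{R+L+1}$. By \eqref{excision} and Alexander duality, $b_k(D)$ is the dimension of the \v{C}ech cohomology group $\check H^{d-k-1}(V_D)$. So if $V$ misses $B_{R+L+1}$, all three terms of \eqref{compare} vanish.

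Suppose instead that $V$ meets $B_{R+L+1}$. The smallest ball enclosing a finite set is determined by a centered simplex. Since the third event was discarded, the Euclidean \v{C}ech complexes of $\phi(P_x)$ at radii $1$ and $1+2\eta$ agree, and so both equal $\cC(P_x,r)$. By the nerve theorem, the inclusion of the union of unit balls about $\phi(P_x)$ into $\phi(U(P_x))$ is a homology isomorphism. By Alexander duality, the inclusion between their complements in $\R^d\cup\{\infty\}$ is an isomorphism on \v{C}ech cohomology. The parts of these complements in $B_{R_0}$ are $V_0$ and
$$\widetilde V_0:=B_{R_0}\setminus\phi(U(P_x))\subseteq V_0,$$
and each is open and closed in its complement. Hence $\check H^*(\widetilde V_0)\cong H^*(V_0)$.

The set $\phi^{-1}(\widetilde V_0)$ is nonempty, misses $U(\p_n)$, and has diameter $o(r)$. A site $z$ within $r/8$ of it is empty, and $B(z,r)$ contains it. So it lies in $V_D$ for the cluster $D$ of $z$, and no other cluster can contribute to $T_x$. If $D$ is tame with first site in $B(x,Rr)$, then $\phi(V_D)=\widetilde V_0$ and $T_x=\dim H_{d-k-1}(V_0)$; otherwise $T_x=0$. If $V$ meets $B_{R-L-1}$, then $z\in B(x,(R-L)r)$, and the first alternative holds. This proves \eqref{compare}.

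Since $T_x\le C\Lambda^{k+1}$, negligible events contribute $o(\mu)$ to its first two moments. So, uniformly in $x$, we have $\E[T_x(T_x-1)]=o(\mu)$ and
$$(R-L-1)^d-o(1)\le\frac{\E[T_x]}{\omega_d\mu}\le(R+L+1)^d+o(1).$$
Now integrate over $x$, using
$$\int_MT_x\,dx=(1+o(1))\,\omega_dR^dr^d\sum_z\xi_z,\qquad\int_M\mu(nr^df(x))\,dx=r^dm_k.$$
Letting $n\to\infty$ and then $R\to\infty$ proves the first assertion. If $z\sim z'$, then both sites lie in $B(x,Rr)$ for every $x\in B(z,r)$. So the left side of the second assertion is at most $Cr^{-d}\int_M\E[T_x(T_x-1)]\,dx=o(m_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cech}]
If $\Lambda\ge C\log n$ for a large $C$, then $m_k\to0$ and $\E[\beta_k]$ is bounded by \eqref{upper}. So assume that $\Lambda=O(\log n)$. By Lemma \ref{moments} and \eqref{variance}, the mean and variance of $\hW_k(\p_n)$ are both asymptotic to $m_k$. Also $u=O(q)=O(m_k)$. Lemmas \ref{sandwich} and \ref{reduce} now give the statements about $\E[\beta_k]$ and $\var[\beta_k]$. A nonnegative integer variable with bounded mean has an atom of mass bounded below, which completes the proof of (2).

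For (1), note that $m_i/m_j=O(1/\Lambda)$ for $i<j$, so $m_j\to\infty$ for all $j\ge k$. Let $I_j$ be the number of sites with $\xi_z(\p_n)>0$ in degree $j$. Since the dependency graph has bounded degree,
$$\var\big[\hW_j(\p_n)-I_j\big]\le C\sum_z\E[\xi_z(\xi_z-1)]=o(m_j).$$
So $\beta_j^*-(I_j-\E[I_j])/\sqrt{m_j}$ tends to zero in $L^2$. For $i<j$, the covariance of $I_i$ and $I_j$ is $O(m_i)=o(\sqrt{m_im_j})$. A linear combination of the $I_j/\sqrt{m_j}$ is a sum over sites whose third absolute moments add up to $O(m_k^{-1/2})$. Theorem \ref{stein} and the Cram\'er-Wold device finish the proof.
\end{proof}

\section{Vietoris-Rips complexes}

The Vietoris-Rips complex can have homology in every degree, even in the plane, and it has no description by a union of balls. For the uniform distribution on a smooth convex body, Kahle \cite{Kahle} showed that $\E[\beta_k]/n$ decays exponentially in $\Lambda$, so that $\beta_k$ vanishes once $\Lambda$ is a large multiple of $\log n$. Such bounds leave open whether $\E[\beta_k]$ could linger below $\Lambda^{2k+2}$ over a long range, where Theorem \ref{clt} would say nothing. The next theorem rules this out. Its proof applies equally to the \v{C}ech complex, for every $M$ and $f$ allowed in Section 2.

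\begin{thm}\label{range}
Fix $k\ge1$. There are a constant $C$ and a function $\Lambda_k(r)=\Theta(\log(1/r))$ such that the following hold when $\Lambda\to\infty$.
\begin{enumerate}
\item If $\Lambda-\Lambda_k(r)\to+\infty$, then a.a.s.\ $\beta_k\le\beta_k(M)$, with equality if $k\ne d$.
\item If $\Lambda-\Lambda_k(r)\to-\infty$, then $\beta_k\to\infty$ in probability.
\item If $\Lambda\le\Lambda_k(r)-C\log\log(1/r)$, then $\E[\beta_k]/\Lambda^{2k+2}\to\infty$, and so $\beta_k^*\Rightarrow\cN(0,1)$.
\end{enumerate}
\end{thm}

Note that $\log(1/r)\simeq d^{-1}\log n$ when $1\le\Lambda=O(\log n)$.

The idea is to compare two intensities at the same radius. Thinning the sample makes empty balls more likely, and it cannot destroy a cycle unless it deletes one of its vertices. So we need cycles with few vertices.

\begin{definition}
Let $D$ be a cluster of $P$. A set $Q\subseteq P$ is a {\it witness} for $D$ if some nonzero class in $H_{k+1}(K(P\cup D),K(P))$ is represented by a chain with all its vertices in $Q\cup D$.
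\end{definition}

\begin{lemma}\label{survive}
If $Q$ is a witness for $D$ and $Q\subseteq P'\subseteq P$, then every site of $D$ is active for $P'$.
\end{lemma}

\begin{proof}
The set $D$ lies in a cluster $D'$ of $P'$, and the given chain is a relative cycle of $(K(P'\cup D'),K(P'))$. If it were trivial there, it would be trivial in $(K(P\cup Z),K(P))$. But $P^+$ is full, so
$$H_{k+1}(K(P\cup Z),K(P))\cong H_{k+1}(K(P^+),K(P)),$$
and $H_{k+1}(K(P\cup D),K(P))$ is a direct summand of this space.
\end{proof}

\begin{lemma}\label{witness}
Fix $\epsilon>0$ and $A>0$. For all small $r$ and large $\Lambda$, the following holds for each site $z$ with probability at least $1-e^{-A\Lambda}$. If $z$ lies in an active cluster $D$ of $\p_n$ with $|D|\le s$, then $D$ has a witness with at most $\epsilon\Lambda$ points.
\end{lemma}

\begin{proof}
Write $P=\p_n$. Let $J$ be a large constant, and for $1\le j\le J$ put $h_j=32^{-j}r$. Fix maximal $h_j$-separated sets $Z_j\subseteq M$. The sets
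$$\Gamma_j=\{x\in\Omega_z:h_j/16\le\dist(x,P)<h_j\}$$
are disjoint, so one of them has volume at most $Cr^d/J$. Choose such a $j$ and put $h=h_j$.

Let $P_0$ be a maximal $h_J/16$-separated subset of $P$. It has at most $C_J$ points in $\Omega_z$, where $C_J$ denotes a constant depending on $J$. Let $P_1$ consist of the points $v\in P\cap B(z,2sr)$ for which some ball $B(y_v,h/4)$ with $\dist(y_v,v)\le3h/4$ misses $P_0$. Delete, one at a time, all points of $P\cap B(z,2sr)$ outside $P_0\cup P_1$. By Lemma \ref{link}, each step is a homotopy equivalence for both $K(P)$ and $K(P\cup D)$, and so preserves their relative homology. Every simplex meeting $D$ lies in $B(z,2sr)$. Hence $P_1\cup(P_0\cap\Omega_z)$ is a witness.

It remains to bound $|P_1|$. If $v\in P_1$, then each point of $B(y_v,h/8)$ is at distance at least $h/8$ from $P_0$, and so at least $h/16$ from $P$. Therefore
$$B(y_v,h/8)\subseteq\Gamma_j\cap B(v,h).$$
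Let $G$ be the union of those balls $B(z',h)$, $z'\in Z_j$, which meet $P_1$. Then $P_1\subseteq G$. For each such $z'$, the ball $B(z',2h)$ contains a part of $\Gamma_j$ of volume at least $ch^d$. These balls have bounded overlap, so
$$\vol(G)\le C\vol(\Gamma_j)\le Cr^d/J,$$
with $C$ independent of $J$.

Thus $G$ belongs to a deterministic family of at most $C_J$ sets, each of volume at most $Cr^d/J$. The probability that one of them contains more than $\epsilon\Lambda/2$ points of $P$ is at most $C_J(C/(\epsilon J))^{\epsilon\Lambda/2}$. Take first $J$ and then $\Lambda$ large.
\end{proof}

Now fix a small $r$, let the intensity $n$ vary over the positive reals, and regard $u$ as a function of $\Lambda$. This function is continuous.

\begin{lemma}\label{decay}
There are constants $c$ and $\Lambda_{\min}$ such that for all small $r$,
$$u(\Lambda')\le2e^{-c(\Lambda'-\Lambda)}u(\Lambda)\qquad\text{whenever }\Lambda_{\min}\le\Lambda\le\Lambda'.$$
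\end{lemma}

\begin{proof}
Suppose first that $\Lambda'\le2\Lambda$. The site $z$ is empty with probability $e^{-\nu_z\Lambda}$, where $\nu_z$ does not depend on $\Lambda$ and is at least a constant $\nu>0$. Let $p_z$ be the probability that $z$ is active at parameter $\Lambda$. Let $p_z'$ be the probability, at parameter $\Lambda'$, that $z$ lies in a cluster having a witness with at most $\nu\Lambda/2$ points. By Lemmas \ref{ubounds}, \ref{wild} and \ref{witness} and \eqref{schoice}, we have $\sum_zp_z'\ge u(\Lambda')/2$ if $\Lambda_{\min}$ is large.

Condition both samples on $z$ being empty. They are then Poisson processes on $M\setminus B(z,r/8)$, and the sparser one is obtained from the denser by keeping each point with probability $\Lambda/\Lambda'$. A witness of the stated size is kept with probability at least
$$(\Lambda/\Lambda')^{\nu\Lambda/2}\ge e^{-\nu(\Lambda'-\Lambda)/2}.$$
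By Lemma \ref{survive},
$$e^{\nu_z\Lambda}p_z\ge e^{-\nu(\Lambda'-\Lambda)/2}\,e^{\nu_z\Lambda'}p_z'.$$
Summing over $z$ gives $u(\Lambda')\le2e^{-\nu(\Lambda'-\Lambda)/2}u(\Lambda)$. In particular $u(2\Lambda)\le e^{-\nu\Lambda/4}u(\Lambda)$ if $\Lambda_{\min}$ is large. Repeated doubling gives the general case with $c=\nu/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Let $\Lambda_k(r)$ be the least $\Lambda\ge\Lambda_{\min}$ with $u(\Lambda)=1$. By Lemma \ref{ubounds}, it exists for small $r$ and is $\Theta(\log(1/r))$. If $\Lambda$ exceeds a large multiple of $\log n$, then we are in case (1) and a.a.s.\ no site is empty, so $\beta_k=\beta_k(M)$. We may therefore assume that $\Lambda=O(\log n)$ and use Lemma \ref{reduce}.

In case (1), Lemma \ref{decay} gives $u\to0$. So a.a.s.\ $\hW_k(\p_n)=0$, $\Delta=0$, and no cluster is wild. Now apply Lemma \ref{sandwich}.

In case (2), Lemma \ref{decay} gives $u\to\infty$. The number of sites with $\xi_z(\p_n)>0$ has mean $q=\Theta(u)$ and variance $O(q)$, so $\hW_k(\p_n)\ge q/2$ a.a.s. Since $\E|\Delta|=o(q)$, we have $\beta_k\ge q/3$ a.a.s.

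In case (3), this bound and Lemma \ref{decay} give $\E[\beta_k]\ge c(\log(1/r))^{cC}$, while $\Lambda=O(\log(1/r))$. Choose $C$ with $cC>2k+2$ and apply Theorem \ref{clt}.
\end{proof}

\section{Comments}

Several questions are not answered by these results.

\medskip

\noindent{\bf 1.} For the Vietoris-Rips complex, we have not proved a central limit theorem when $\Lambda_k(r)-\Lambda$ tends to infinity more slowly than $C\log\log n$. The difficulty is that one cluster might carry many independent cycles. A uniform bound on the third moment of $\xi_z$, given $\xi_z>0$, would close the gap. We do not know whether such a bound holds.

\medskip

\noindent{\bf 2.} The lower bound on $f$ is essential to the method, since it keeps the clusters small. The setting of \cite{KM} also allows densities such as the Gaussian. There the local average degree passes through all values between $0$ and order $\Lambda$, and a different argument is needed.

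\medskip

\noindent{\bf 3.} Theorems \ref{clt} and \ref{range} allow a convex boundary, but Theorem \ref{cech} does not. By analogy with the formula for $\beta_0$ in \cite{PY}, one expects an additional boundary term in the mean, which should dominate in the upper part of the dense regime when $d\ge3$.

\end{document}
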